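\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Push}{Push}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

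\title[Monodromy of $3$-jet ample linear systems]{On the monodromy group of a $3$-jet ample linear system on a projective surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The smooth curves in a linear system $|L|$ on a complex projective surface $X$ determine a monodromy group inside a mapping class group. We show that if $X$ is simply connected, $L$ is $3$-jet ample and the genus is at least $5$, then this group is the full stabilizer of an $r$-spin structure. The number $3$ is optimal; the best previous result, due to Banerjee and Salter, requires $L$ to be at least $7$-jet ample. We also remove the hypothesis of simple connectivity: for every $X$ and every $4$-jet ample $L$, we give a topological description of the vanishing cycles and of a generating set for the monodromy group. The proof extracts a disk-pushing subgroup from the family of curves with a triple point.
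\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective surface and $L$ a very ample line bundle on $X$. Write $U_L \subset |L|$ for the locus of smooth curves, and fix $E \in U_L$, of genus $g$. Parallel transport defines a homomorphism
\[
\rho_L: \pi_1(U_L) \to \Mod(E)
\]
to the mapping class group of $E$. Our subject is its image $\Gamma_L$, together with Donaldson's question \cite{Don} of which simple closed curves on $E$ are vanishing cycles of nodal degenerations in $|L|$.

For plane curves of degree $d$, the action on homology was computed by A. Beauville \cite{Bea}. N. Salter \cite{Sal16} showed that $\Gamma_L$ preserves a $(d-3)$-spin structure, and that it is the whole stabilizer when $d = 5$. In general, if $X$ is simply connected, a maximal root of $K_X \otimes L$ gives an invariant $r$-spin structure $\phi_L$, and one asks whether $\Gamma_L$ equals the stabilizer $\Mod(E)[\phi_L]$. For toric surfaces (with $E$ non-hyperelliptic and $g \ge 5$) this follows from work of R. Cr\'etois--L. Lang \cite{CL}, Salter \cite{Sal19} and A. Calderon--Salter \cite{CS}. I. Banerjee and Salter treated complete intersections in \cite{BS24}. In \cite[Theorem A]{BS25} they proved the equality on every simply connected surface, for $L$ the tensor product of a $6$-jet ample bundle and a very ample bundle.\footnote{$L$ is {\em $k$-jet ample} if $H^0(L) \to \bigoplus_i L/\fm_{x_i}^{k_i}L$ is surjective for all distinct points $x_i$ and positive integers $k_i$ with sum $k+1$. The property is additive under tensor product, and $1$-jet ample means very ample.} Such an $L$ is $7$-jet ample.

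Our first theorem finds the exact order of jet ampleness that is needed. It also shows that a condition at a single point of $X$ is enough.

\begin{definition}\label{def:good}
Let $\sigma: X' \to X$ be the blowup at a point $p$, with exceptional curve $Z$, and set $L' = \sigma^*L(-3Z)$. We call $p$ a {\em good point} for $L$ if $|L'|$ defines a finite morphism $\psi: X' \to \P^n$ with $n \ge 4$, which embeds $Z$ and is an immersion of $X'$ at some point of $Z$.
\end{definition}

\begin{maintheorem}\label{thm:A}
Suppose that $X$ is simply connected and $g \ge 5$. If $L$ is $3$-jet ample, or if $L$ is very ample and has a good point, then
\[
\Gamma_L = \Mod(E)[\phi_L].
\]
The vanishing cycles are exactly the nonseparating curves $a$ with $\phi_L(a) = 0$.
\end{maintheorem}

Thus the $k^{th}$ power of a very ample bundle is covered for $k \ge 3$, where \cite{BS25} requires $k \ge 7$. One cannot replace $3$ by $2$. The bundle $\cO(2,m)$ on $\P^1 \times \P^1$ is $2$-jet ample for $m \ge 2$, but its smooth sections are hyperelliptic of genus $m-1$, so that $\Gamma_L$ has infinite index for $m \ge 4$.

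Theorem \ref{thm:A} does not ask that $L$ be a tensor product. This lets us answer a question from the introduction of \cite{BS25}: whether a $K3$ surface of Picard rank one can carry a Lefschetz pencil with full monodromy.

\begin{corollary}\label{cor:K3}
Let $X$ be a $K3$ surface with $\Pic(X) = \Z L$, where $L$ is ample and $L^2 \ge 26$. Then $\Gamma_L = \Mod(E)$.
\end{corollary}

The remaining results concern surfaces that need not be simply connected. Banerjee showed that $\Gamma_L$ can then have infinite index \cite{Ban24}, and has studied its action on character varieties \cite{Ban26}. To our knowledge, neither the group nor the set of vanishing cycles had been determined.

Set $A = (K_X \otimes L)^{-1}$, and let $A^\times$ be the complement of the zero section. By adjunction $TE \cong A|_E$, so the tangent vectors of a simple closed curve on $E$ trace out a loop in $A^\times$. A nonseparating curve is {\em admissible} if this loop is null-homotopic. It is a {\em unit curve} if this loop is homotopic to a generator of the fundamental group of a fiber. When $X$ is simply connected, these conditions say that $\phi_L$ takes the value $0$, respectively $\pm 1$.

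If $p$ is a good point, then $|L|$ contains a curve whose only singularity is an ordinary triple point at $p$. Take $E$ to be a nearby smooth curve, and let $b \subset E$ be one of the three boundary components of the Milnor fiber at $p$. It is a unit curve.

\begin{maintheorem}\label{thm:B}
Let $X$ be any smooth projective surface, and let $L$ be very ample with a good point.
\begin{enumerate}
\item Every admissible curve $a$ with $i(a,b) = 1$ is a vanishing cycle, and the Dehn twists about these curves generate $\Gamma_L$.
\item A curve $a$ is a vanishing cycle if and only if it is admissible and there are unit curves $b = b_0, b_1, \dots, b_k$ with $i(b_{j-1}, b_j) = 1$ for all $j$ and $i(b_k, a) = 1$.
\end{enumerate}
\end{maintheorem}

Here $i$ denotes geometric intersection number. By Proposition \ref{prop:good}, the theorem applies to every $4$-jet ample bundle. It applies to every $3$-jet ample bundle other than $\cO(3)$ on $\P^2$ and bundles of fiber degree $3$ on $\P^1$-bundles. For many fundamental groups, including all finite and all abelian ones, the curve $b$ can be eliminated from the answer.

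\begin{maintheorem}\label{thm:C}
For every virtually polycyclic group $G$ there is a number $g_0(G)$, with $g_0(1) = 5$, having the following property. Suppose that $\pi_1(X) \cong G$, that $L$ is very ample with a good point, and that $g \ge g_0(G)$. Then $a$ is a vanishing cycle if and only if it is admissible and $i(a,c) = 1$ for some simple closed curve $c$ that is null-homotopic in $X$.
\end{maintheorem}

We do not treat every very ample bundle, and so we do not settle \cite[Conjecture 1.6]{BS24}. We also do not know whether Theorem \ref{thm:C} holds for all $G$.

The proof combines two ideas from the literature. The first is Salter's \cite[Section 8]{Sal19}: on a surface with an $r$-spin structure, all admissible twists can be recovered from the maps that push one side of a curve of winding number $-1$ around the surface. The second is M. Nori's exact sequence for the fundamental group of an algebraic fibration \cite{Nor}. As in \cite{Bea, BS25}, the first vanishing cycles come from a singularity. The new step is the passage from local to global. The arguments of \cite{Sal19, BS25} build a configuration of vanishing cycles that fills $E$. We instead regard the pushing maps lying in $\Gamma_L$ as defining a covering space of the family of curves with a triple point at $p$. This cover has a section over the curves that pass through a second point close to $p$, and Nori's sequence then determines it.

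\para{Outline} Section \ref{sec:adjoint} describes the constraints on $\Gamma_L$, and Section \ref{sec:mcg} gathers the surface topology that we need. Section \ref{sec:triple} studies the linear system of curves with a triple point, and Section \ref{sec:local} finds the vanishing cycles near that point. Section \ref{sec:push} contains the main step, Proposition \ref{prop:main}. The theorems are deduced in Section \ref{sec:proofs}.

\section{The adjoint bundle and constraints on monodromy}\label{sec:adjoint}

\subsection{Linear systems} For $s \in H^0(L)$, write $C_s$ for the curve $\{s = 0\}$. We abbreviate $\Gamma_L$ to $\Gamma$. The following is classical; see \cite{Lam}.

\begin{fact}\label{fact:lefschetz}
Let $L$ be very ample, with $(X,L) \ne (\P^2, \cO(1))$.
\begin{enumerate}
\item The discriminant $|L| \setminus U_L$ is an irreducible hypersurface, and its general point is a curve with a single node. Consequently $\Gamma$ is generated by the twists about vanishing cycles, and acts transitively on the vanishing cycles.
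\item (Zariski) If $U$ is a nonempty Zariski-open subset of an affine or projective space and $\ell$ is a general line, then $\pi_1(\ell \cap U) \to \pi_1(U)$ is surjective.
\end{enumerate}
\end{fact}

\begin{theorem}[Nori {\cite[Lemma 1.5]{Nor}}]\label{thm:nori}
Let $f: V \to Y$ be a morphism of smooth connected complex varieties. Then $f$ is a topological fiber bundle over a nonempty Zariski-open subset of $Y$. If the general fiber $\Phi$ is connected and every fiber contains a point at which $f$ is smooth, then
\[
\pi_1(\Phi) \to \pi_1(V) \to \pi_1(Y) \to 1
\]
is exact.
\end{theorem}

\subsection{Winding numbers} For a surface $\Sigma$, let $T^\times \Sigma$ be the space of nonzero tangent vectors. The {\em Johnson lift} of an oriented curve or arc in $\Sigma$ is the path in $T^\times \Sigma$ given by its velocity. At a smooth point $x$ of $C_s$, the exact sequence $0 \to T_xC_s \to T_xX \xrightarrow{ds} L_x \to 0$ identifies $T_xC_s$ with $A_x$. We obtain a map
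\[
\iota_s: T^\times(C_s^{\mathrm{sm}}) \to A^\times,
\]
depending continuously on $s$. Let $\zeta \in \pi_1(A^\times)$ be the class of the fiber. It is central, and generates the kernel of $\pi_1(A^\times) \to \pi_1(X)$. This kernel is $\Z/r\Z$, where $r \ge 0$ generates the image of $c_1(A): \pi_2(X) \to \Z$.

Thus a nonseparating curve is admissible if $\iota_s$ sends its Johnson lift to $1$, and a unit curve if it sends the lift to $\zeta^{\pm 1}$. Neither condition depends on the orientation.

\begin{lemma}\label{lem:constraint}
Parallel transport along a path in $U_L$ preserves admissible curves and unit curves. In particular, so does $\Gamma$. Every nonseparating vanishing cycle is admissible.
\end{lemma}

\begin{proof}
Lift the path to a path $s_t$ in $H^0(L)$. The maps $\iota_{s_t}$ provide a homotopy between the two loops in $A^\times$. For the last claim, write the smoothing of a node as $w_1w_2 = \tau$. A local frame of $A$ corresponds to the vector field $\sqrt{-1}(w_1\partial_{w_1} - w_2\partial_{w_2})$, which is tangent to the vanishing cycle. The frame is defined on a ball, so the loop is null-homotopic.
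\end{proof}

Call a connected subsurface $\Sigma \subset E$ {\em $X$-trivial} if $\pi_1(\Sigma) \to \pi_1(X)$ is trivial. In that case $\iota_s$ maps $\pi_1(T^\times \Sigma)$ into $\langle \zeta \rangle = \Z/r\Z$. Evaluation on Johnson lifts assigns a winding number $\phi(c) \in \Z/r\Z$ to each oriented curve $c \subset \Sigma$. By Humphries--Johnson \cite{HJ},
\begin{equation}\label{eq:TL}
\phi(T_c(d)) = \phi(d) + \langle d, c \rangle \phi(c),
\end{equation}
and the winding numbers of the three boundary curves of a pair of pants, oriented with the pants on the left, sum to $-1$.

If $X$ is simply connected and $g \ge 2$, then $\pi_2(X) = H_2(X;\Z)$ and $\Pic(X)$ is a saturated subgroup of $H^2(X;\Z)$. So $r$ is the largest integer for which $A$ has an $r^{th}$ root $N$. The map $N^\times \to A^\times$ is the universal cover, and $\phi$ is the $r$-spin structure $\phi_L$ of \cite{Sal16, BS25}.

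\section{Tools from surface topology}\label{sec:mcg}

We use \cite{FM} as a general reference, and write $\Sigma_{h,1}$ for a compact surface of genus $h$ with one boundary component. The braid relation will be used in the form
\begin{equation}\label{eq:braid}
T_b^{\pm 1}(a) = T_a^{\mp 1}(b) \qquad \text{when } i(a,b) = 1.
\end{equation}

\subsection{Pushing one side of a curve} Let $b \subset E$ be nonseparating, with a chosen side. Cut $E$ along $b$ and attach a disk, the {\em cap}, to the boundary circle on the chosen side. The result $\wh E$ has one boundary component. Fix a nonzero tangent vector at the center $o$ of the cap. Dragging the cap along a loop of tangent vectors and regluing defines a homomorphism
\[
\Push: \pi_1(T^\times \wh E) \to \Mod(E);
\]
see \cite[Section 4.2.5]{FM} or \cite[Section 2.2]{Sal19}. It sends the Johnson lift of a simple loop to $(T_cT_{c'}^{-1})^{\pm 1}$, where $c, c'$ are the parallel copies of the loop on the two sides of the cap. It is natural: for a diffeomorphism $h$ respecting $b$ and the chosen side,
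\begin{equation}\label{eq:natural}
h \Push(\gamma) h^{-1} = \Push(h_*\gamma).
\end{equation}

\begin{lemma}\label{lem:transitive}
Let $a, a'$ be curves that cross $b$ once and agree near $b$. Regard them as arcs in $\wh E$ from $o$ to $\partial \wh E$, by adding a common segment in the cap. Let $\gamma$ be the Johnson lift of the first arc followed by the inverse of the Johnson lift of the second. Then $\Push(\gamma)$ or its inverse takes $a$ to $a'$.
\end{lemma}

\begin{proof}
Dragging the cap along the first arc shrinks that arc to a short segment at $\partial \wh E$. Dragging it back along the second arc stretches this segment onto the second arc.
\end{proof}

\subsection{Subgroups invariant under a twist}

\begin{lemma}\label{lem:propagate}
Let $Q$ be a connected subsurface of a surface $M$, containing the basepoint. Let $c \subset M$ be a simple closed curve missing the basepoint, such that $c \cap Q$ is a single arc not separating $Q$. If a subgroup $J \le \pi_1(M)$ is $T_c$-invariant and contains the image of $\pi_1(Q)$, then it contains the image of $\pi_1(Q \cup c)$.
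\end{lemma}

\begin{proof}
There is a based loop $\gamma$ in $Q$ crossing $c$ once. Let $\gamma_1$ be its initial segment up to $c$. Then $J$ contains $T_c(\gamma)\gamma^{-1} = \gamma_1 c^{\pm 1}\gamma_1^{-1}$, which generates $\pi_1(Q \cup c)$ together with $\pi_1(Q)$.
\end{proof}

\subsection{Subsurfaces} The next two lemmas serve to deduce Theorem \ref{thm:C} from Theorem \ref{thm:B}. The first is an instance of A. Putman's connectivity trick \cite{Put}. The pigeonhole argument in the second is due to N. Dunfield--W. Thurston \cite{DT}.

\begin{lemma}\label{lem:connected}
Let $g \ge 2h+1$. Any two subsurfaces of $E$ homeomorphic to $\Sigma_{h,1}$ are joined by a sequence of such subsurfaces in which consecutive terms are disjoint up to isotopy.
\end{lemma}

\begin{proof}
The group $\Mod(E)$ acts transitively on these subsurfaces. So it is enough to join one of them, $\Sigma$, to its images under a set of generators and their inverses. Take the Lickorish generators, and let $\Sigma$ consist of the first $h$ handles. Only one generator fails to preserve $\Sigma$, and it is supported on the first $h+1$ handles. The remaining handles contain a copy of $\Sigma_{h,1}$ disjoint from $\Sigma$ and from its image.
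\end{proof}

\begin{lemma}\label{lem:polycyclic}
Let $G$ be virtually polycyclic and $m \ge 1$. There is an $h$ such that every homomorphism $\pi_1(\Sigma_{h,1}) \to G$ is trivial on some subsurface homeomorphic to $\Sigma_{m,1}$.
\end{lemma}

\begin{proof}
Suppose the statement holds, for all $m$, for a normal subgroup $N$ and for $G/N$. Then it holds for $G$: first pass to a subsurface of large genus that maps into $N$. So we may assume that $G$ is $\Z$ or is finite. A homomorphism to $\Z$ is a multiple of the algebraic intersection number with a nonseparating curve, so there $h = m+1$ works.

Let $G$ have order $k$. In a row of $k$ handles, choose nonseparating simple based loops $y_1, \dots, y_k$, one in each handle. Orient them so that each product $y_{i+1}\cdots y_j$ is represented by a simple closed curve, their band sum. Two of the $k+1$ products $y_1 \cdots y_j$, $0 \le j \le k$, have the same image in $G$. Hence some $y_{i+1} \cdots y_j$ is a nonseparating curve in the kernel.

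It follows that $\Sigma_{k^2,1}$ contains $k$ disjoint handles, each containing a nonseparating curve $x_j$ in the kernel. Repeat the argument in these handles, with $y_j$ crossing $x_j$ once. This gives a curve in the kernel crossing some $x_j$ once, and so a one-holed torus on which the homomorphism is trivial. For $h = mk^2$ we get $m$ disjoint such tori, which we join by bands.
\end{proof}

\section{Curves with a triple point}\label{sec:triple}

We keep the notation of Definition \ref{def:good}, and identify $H^0(L')$ with the sections of $L$ vanishing to order at least $3$ at $p$. Note that $L'$ has degree $3$ on $Z$. So $\psi$ embeds $Z$ exactly when $H^0(L') \to H^0(L'|_Z)$ is onto, and $\psi(Z)$ is then a twisted cubic.

\subsection{Existence of good points}

\begin{proposition}\label{prop:good}
Let $L$ be $3$-jet ample. Then $L$ has a good point, unless $(X,L) = (\P^2, \cO(3))$, or $X$ is a $\P^1$-bundle over a curve and $L$ has degree $3$ on the fibers.
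\end{proposition}

\begin{proof}
Embed $X$ by $L$. Any four points of $X$ are linearly independent. So every irreducible curve on $X$ has degree at least $3$, with equality only for twisted cubics. For any $p$, jet ampleness shows that $L'$ is globally generated and that $H^0(L') \to H^0(L'|_Z) \cong \fm_p^3/\fm_p^4$ is onto.

Let $\mathcal K$ be the kernel of the surjection from $H^0(L) \otimes \cO_X$ to the jet bundle $J^3L$. The latter has rank $10$ and determinant $(K_X \otimes L)^{10}$. If $\mathcal K = 0$, then $X$ is a del Pezzo surface on which all curves have anticanonical degree at least $3$, so $(X,L) = (\P^2, \cO(3))$. Assume then that $\mathcal K \ne 0$. This gives $h^0(L') \ge 5$, that is, $n \ge 4$.

For general $p$, some section vanishes to order exactly $4$ at $p$. Otherwise, any local holomorphic section $p \mapsto s_p$ of $\mathcal K$ has $s_p$ vanishing to order at least $5$ at $p$. Its derivatives with respect to $p$ then lie in $\mathcal K$ again. So $\mathcal K_p \subset H^0(L)$ is independent of $p$, and its elements vanish identically, a contradiction. A section of order exactly $4$ vanishes simply along $Z$ as a section of $L'$. Therefore $\psi$ is an immersion at a general point of $Z$, and $L'^2 > 0$.

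Choose such a $p$ lying on none of the countably many curves of negative self-intersection. If $p$ is not good, then $\psi$ contracts an irreducible curve $R' \ne Z$. Put $R = \sigma(R')$, so that $L \cdot R = 3R' \cdot Z > 0$. The scheme $R' \cap Z$ lies in a fiber of the embedding $\psi|_Z$, so $R' \cdot Z = 1$. Thus $R$ is a twisted cubic. The Hodge index theorem gives $R^2 - 1 = R'^2 < 0$, and so $R^2 = 0$. A smooth rational curve of square zero is a fiber of a morphism from $X$ to a curve. All fibers have degree $3$, so they are twisted cubics, and $X$ is a $\P^1$-bundle.
\end{proof}

If $L$ is $4$-jet ample, all curves have degree at least $4$ and the exceptions do not occur.

\subsection{Fixing one branch} From now until the end of Section \ref{sec:push}, $L$ is very ample and $p$ is a good point. Fix a small ball $O$ about $p$, a section $e \in H^0(L)$ without zeros on $O$, and a frame $\alpha$ of $A$ over $O$. For $s \in H^0(L')$, let $C'_s \subset X'$ be its divisor as a section of $L'$. Given $z_1 \in Z$, define
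\[
W = \{s \in H^0(L') \mid s(z_1) = 0\}, \qquad W^\circ = \{s \in W \mid C'_s \text{ is smooth and transverse to } Z\}.
\]
For $s \in W^\circ$, the curve $C'_s$ is connected because $L'$ is ample, and the only singularity of $C_s$ is an ordinary triple point at $p$. The branch with tangent direction $z_1$ is the {\em fixed branch}; the other two are the {\em moving branches}.

For $x \in X'$, let $W_x \subset W$ be the sections vanishing at $x$, and put $W_x^\circ = W_x \cap W^\circ$. Set
\[
X^\circ = \{x \in X \setminus \{p\} \mid W_x \ne W \text{ and } W_x^\circ \ne \emptyset\}.
\]
As $\psi$ is finite, $X^\circ$ contains all but finitely many points of $C_s$ for each $s \in W^\circ$.

Call $s \in W$ a {\em $D_5$ section} if $C'_s$ cuts out a divisor $2z + z'$ on $Z$, with $z \ne z'$, and is smooth at $z$. The germ of $C_s$ at $p$ then consists of an ordinary cusp and a transverse smooth branch, so it is a singularity of type $D_5$.

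\begin{lemma}\label{lem:position}
There are distinct points $z_1, z_2 \in Z$ for which the following hold.
\begin{enumerate}
\item $W^\circ$ is nonempty. There is a $D_5$ section $s_* \in W$ cutting out $2z_2 + z_1$, and a $D_5$ section $s_\dagger \in W$ cutting out $2z_1 + z$ for some $z$.
\item $X^\circ$ is Zariski open. The kernel of $\pi_1(A^\times|_{X^\circ}) \to \pi_1(A^\times)$ is central. It is generated by $\alpha \circ \beta$, where $\beta$ is a small circle about $p$ on a moving branch of $C_s$, for any $s \in W^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $z_2$ so that $\psi$ is an immersion there, and then choose $z_1$ general.

(1): By Bertini's theorem, a general member of $|L'|$ is smooth and transverse to $Z$. Hence $W^\circ \ne \emptyset$ for general $z_1$. The embedded tangent plane of $\psi$ at $z_2$ does not contain $\psi(z_1)$. So a general hyperplane through $\psi(z_1)$ and the tangent line of $\psi(Z)$ at $\psi(z_2)$ does not contain this plane; it gives $s_*$. Since $\psi$ is also an immersion at $z_1$, a general hyperplane through the tangent line of $\psi(Z)$ at $\psi(z_1)$ gives $s_\dagger$.

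(2): If $\psi(x) \ne \psi(z_1)$, then $W_x$ is a hyperplane in $W$, and it corresponds to the line through these two points. The closed set $W \setminus W^\circ$ contains only finitely many hyperplanes. So the complement of $X^\circ$ in $X \setminus \{p\}$ is the preimage of the point $\psi(z_1)$ and of finitely many lines through it. If this complement is finite, both the kernel and $\alpha \circ \beta$ are trivial.

Otherwise $Y = \psi(X')$ contains a line through $\psi(z_1)$. As $z_1$ is general, $Y$ contains infinitely many lines and so is covered by them. Since $n \ge 4$, it is neither a plane nor a quadric, so there is just one line through its general point. Thus $Y$ is the birational image of a $\P^1$-bundle over a smooth curve $T$, and we get a rational map $f: X' \dashrightarrow T$. It is nonconstant on $Z$, because $\psi(Z)$ is not a line. Hence $T = \P^1$, and the normalization of $Y$ is a rational normal scroll (possibly a cone) mapping to $Y$ by a linear projection. The map $\psi$ lifts to the normalization and is given by a complete linear system, so $Y$ is itself this scroll.

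A general ruling of $Y$ meets $\psi(Z)$ in exactly one point, as otherwise $Y$ would lie in the $\P^3$ spanned by $\psi(Z)$. It follows that $\psi(Z)$ misses the vertex, if there is one, and that $f$ restricts to an isomorphism $Z \to \P^1$. In particular $f$ is smooth near $Z$, and its general fiber is irreducible. Let $t = f(z_1)$, and let $F \subset X$ be the image of the closure of $f^{-1}(t)$. This is an irreducible curve, smooth at $p$ with tangent direction $z_1$. The only line of $Y$ through $\psi(z_1)$ is a ruling, so $X^\circ$ is the complement of $F$ and a finite set. The moving branches are transverse to $F$. Therefore $\alpha \circ \beta$ is a meridian of the irreducible divisor $A^\times|_F$, and it normally generates the kernel.

It remains to see that this meridian is central. Let $X^* \subset X$ be the complement of $p$ and the indeterminacy points of $f$, and let $\tilde f: A^\times|_{X^*} \to \P^1$ be induced by $f$. Its general fiber $\Phi$ is connected, and every fiber has smooth points near $p$. By Theorem \ref{thm:nori} over the simply connected base $\P^1 \setminus \{t\}$, the group $\pi_1(\Phi)$ surjects onto $\pi_1(A^\times|_{X^* \setminus F}) = \pi_1(A^\times|_{X^\circ})$. Since $t$ is general, $\tilde f$ is a trivial bundle over a disk about $t$. The preimage of a small circle about $t$ is then $\Phi \times S^1$, and its second factor is a meridian commuting with $\pi_1(\Phi)$.
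\end{proof}

We fix $z_1, z_2, s_*, s_\dagger$ as in the lemma.

\section{Vanishing cycles near a triple point}\label{sec:local}

\subsection{Smoothing} For $s \in W^\circ$, choose a Milnor ball for $C_s$ at $p$, and then a small number $\tau > 0$. Set $E_s = C_{s + \tau e}$. This is a smooth curve. It meets the ball in the Milnor fiber $S_s$, a torus with three boundary components. The bounds required of the radius and of $\tau$ are locally uniform in $s$, so we may choose both to vary smoothly over $W^\circ$. Shrinking them changes nothing up to isotopy.

Letting $\tau$ tend to $0$ identifies $E_s \setminus S_s$ with the part of $C_s$ outside the ball, and hence with $C_s \setminus \{p\}$. We make this identification throughout. It is continuous in $s$, and it matches $\iota_{s + \tau e}$ with $\iota_s$ up to homotopy. We write $\iota$ for either map. On the part of the curve that lies in $O$, let $\xi = \iota^{-1}(\alpha)$. This is a nowhere-zero vector field, a unit multiple of the Hamiltonian field of the local equation. For a path $m$ there, $\xi(m)$ denotes its lift by $\xi$.

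Let $b_s$ be the component of $\partial S_s$ on the fixed branch. It is nonseparating, since $S_s$ and its complement are connected and meet along three circles. In a coordinate $w$ on the fixed branch centered at $p$, the field $\xi$ is a unit times $w^2\partial_w$. So $b_s$ is a unit curve.

Form $\wh E_s$ by capping the side of $b_s$ that belongs to $S_s$. Let $\wh S_s$ be the union of $S_s$ and the cap. The cap has coordinate $1/w$, in which $w^2\partial_w$ is constant. So $\xi$ extends over the cap without zeros, uniquely up to a contractible choice. We take $\xi(o)$ as base vector. Map the cap into the ball $O$, and extend $\iota$ over it by sending $\xi$ to $\alpha$. This gives a homomorphism
\[
\kappa_s: \pi_1(T^\times \wh E_s) \to \pi_1(A^\times),
\]
which kills every loop of the form $\xi(m)$. Finally, viewing $\Gamma$ as a subgroup of $\Mod(E_s)$, define
\[
H_s = \Push^{-1}(\Gamma) \le \pi_1(T^\times \wh E_s).
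\]

A path from $s$ to $s'$ in $W^\circ$ gives a path of smooth curves in $U_L$. Parallel transport along it respects $S_s$, $b_s$, $\xi$, $\ker \kappa_s$ and the monodromy group. By \eqref{eq:natural},
\begin{equation}\label{eq:transport}
\text{parallel transport along any path in $W^\circ$ takes $H_s$ to $H_{s'}$.}
\end{equation}

\subsection{The $D_5$ configuration} Let $s_0$ be a $D_5$ section. Choose a Milnor ball $B \subset O$ for $C_{s_0}$ at $p$, and a small neighborhood $\cN$ of $s_0$ in $H^0(L)$. For $s \in W \cap \cN$, the curve $C'_s$ meets $\sigma^{-1}(B)$ in two disjoint disks. Let $\Delta_s$ be the one that has intersection number $2$ with $Z$. For $s \in W^\circ \cap \cN$, put
\[
M_s = S_s \cup (\Delta_s \setminus Z) \subset E_s.
\]
Up to a collar, $M_s$ is the Milnor fiber $E_s \cap B$ of the $D_5$ singularity. It is obtained from $S_s$ by attaching a pair of pants along two boundary components.

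\begin{lemma}\label{lem:D5}
There are vanishing cycles $a_1, a_1', a_2, a_3, a_4$ for $|L|$ in $M_s$, of winding number zero with respect to $\xi$, with the following properties.
\begin{enumerate}
\item $a_2$ meets each of $a_1, a_1', a_3$ once, $a_3$ meets $a_4$ once, and all other pairs are disjoint. The five twists generate the monodromy group of the singularity in $\Mod(M_s)$.
\item $M_s$ is a regular neighborhood of the five curves, and $S_s$ is a regular neighborhood of the first four.
\item The two components of $\partial S_s$ adjacent to $\Delta_s$ each meet $a_4$ once. The third bounds a pair of pants together with $a_1$ and $a_1'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The miniversal deformation of the singularity is
\[
u(v^2 - u^3) + \lambda_0 + \lambda_1u + \lambda_2u^2 + \lambda_3u^3 + \lambda_4v.
\]
Taking second derivatives shows that a fiber has a triple point only when $\lambda$ lies on the $\lambda_3$-axis. The punctured axis is connected, so to describe the pair $(M_s, S_s)$ we may use the curve $u(v^2 - u^3 - \epsilon u^2) = 0$ with $\epsilon > 0$. This is a nodal cubic with a line through its node.

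Move the line to $u = \delta$, where $0 < \delta \ll \epsilon$. The real picture now has three double points and two bounded regions: a small triangle, and the loop of the cubic. By the theory of divides \cite{AC75, AC99}, these give a distinguished set of five vanishing cycles forming a spine of $M_s$. The cycle of a region meets the cycle of each of its corners once, and there are no other intersections. Let $a_2$ belong to the triangle, $a_3$ to the node of the cubic, $a_1, a_1'$ to the other two corners of the triangle, and $a_4$ to the loop. The triangle is a divide for the triple point, so the first four cycles form a spine of $S_s$. This gives (1) and (2).

The curves $a_1, a_1', a_3$ cut $S_s$ into three pairs of pants, each containing one component of $\partial S_s$. The arc $a_4 \cap S_s$ runs through the two that border $a_3$. This gives (3). The winding numbers vanish by the computation in Lemma \ref{lem:constraint}.

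Finally we check that these are vanishing cycles for $|L|$. As $L$ is very ample, there are local coordinates at $p$ of the form $e_1/e, e_2/e$ with $e_i \in H^0(L)$. Adding small multiples of $e, e_1, e_2$ to $s_0$ therefore produces a morsification of the singularity inside $\cN$, and with it a distinguished set of nodal degenerations. By Fact \ref{fact:lefschetz}(1) we can perturb these degenerations so that they acquire no other singular point. So one distinguished set of vanishing cycles of the singularity consists of vanishing cycles for $|L|$. All vanishing cycles of the singularity are images of these under the group generated by their twists \cite[Chapter 2]{AGV}.
\end{proof}

When $s_0 = s_\dagger$, the fixed branch lies in $\Delta_s$, and so $i(a_4, b_s) = 1$. When $s_0 = s_*$, the curve $b_s$ is the third component in (3). In the latter case we write $\wh M_s \subset \wh E_s$ for the union of $M_s$ and the cap. It has genus $2$ and one boundary component, and the chain $a_1, a_2, a_3, a_4$ is a spine for it.

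\begin{lemma}\label{lem:localpush}
For $s \in W^\circ$ near $s_*$, we have $\xi(\pi_1(\wh M_s)) \le H_s$. For every $s \in W^\circ$, we have $\xi(\pi_1(\wh S_s)) \le H_s$.
\end{lemma}

\begin{proof}
Let $J = \{m \in \pi_1(\wh M_s, o) \mid \xi(m) \in H_s\}$. Each $T_{a_j}$ lies in $\Gamma$ and is supported away from $b_s$, so it preserves $H_s$. As $a_j$ has winding number zero, $T_{a_j}$ preserves $\xi$ up to a homotopy supported near $a_j$. So $J$ is invariant under each $T_{a_j}$.

The curves $a_1, a_1'$ bound an annulus $Q \subset \wh M_s$ containing the cap. Its core $m$ has winding number zero, so $\xi(m)$ is its Johnson lift. Thus $\Push(\xi(m)) = (T_{a_1}T_{a_1'}^{-1})^{\pm 1}$, which lies in $\Gamma$. Hence $J$ contains $\pi_1(Q)$. Apply Lemma \ref{lem:propagate} to $a_2$, $a_3$, $a_4$ in turn, each time enlarging $Q$ by a neighborhood of the curve. We find $J = \pi_1(\wh M_s)$. The second claim follows from the first by \eqref{eq:transport}, as $W^\circ$ is connected.
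\end{proof}

\section{The push subgroup}\label{sec:push}

The aim of this section is to promote Lemma \ref{lem:localpush} to the whole surface.

\begin{proposition}\label{prop:main}
For every $s \in W^\circ$, we have $\ker \kappa_s \le H_s$.
\end{proposition}

\begin{proof}
By \eqref{eq:transport}, it is enough to prove this for one $s$. Take $B$, $\cN$ and $\Delta_s$ to be those attached to $s_*$. There are four steps.

\para{Step 1: A covering space} Let $\mathcal T \to W^\circ$ be the bundle with fiber $T^\times \wh E_s$. Define a {\em sheet} over $(s,v) \in \mathcal T$ to be a homotopy class of paths in $T^\times \wh E_s$ from $\xi(o)$ to $v$, taken modulo precomposition with elements of $H_s$. By \eqref{eq:transport}, the sheets form a covering space $\mathcal Y \to \mathcal T$. Over each fiber it restricts to the cover corresponding to $H_s$. Set
\[
V = \{(s,v) \mid s \in W^\circ,\ v \in T^\times(C_s \cap X^\circ)\}.
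\]
This is a subset of $\mathcal T$, so $\mathcal Y$ restricts to a cover of $V$. Consider the map
\[
q: V \to A^\times|_{X^\circ}, \qquad q(s,v) = \iota_s(v).
\]
Its fiber over any nonzero vector of $A_x$ is a copy of $W_x^\circ$. Indeed, $V$ is Zariski open in the vector bundle over $A^\times|_{X^\circ}$ with fibers $W_x$, and it meets every fiber. So $V$ is a smooth connected variety, and $q$ is smooth and surjective with connected fibers. Theorem \ref{thm:nori} gives, for general $x$, an exact sequence
\begin{equation}\label{eq:exact}
\pi_1(W_x^\circ) \to \pi_1(V) \xrightarrow{q_*} \pi_1(A^\times|_{X^\circ}).
\end{equation}
Since $q$ commutes with scaling of vectors, we may use the fiber over any nonzero vector of $A_x$. For $x \in O$ we use the fiber over $\alpha(x)$, namely $\{(s, \xi(x)) \mid s \in W_x^\circ\}$.

\para{Step 2: A section over a pencil} Choose $s_\infty \in W$ cutting out $z_1 + z_2 + z_3$ on $Z$, with $z_3 \ne z_2$. Consider the pencil $s_* + ts_\infty$ in $W_{z_2}$. Its member at $t \in \P^1$ cuts out $z_1 + z_2 + z(t)$, where $z(t) = z_2$ only for $t = 0$. Let $\disk$ be a closed disk about $t = 0$ over which the pencil lies in $\cN$.

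For $t$ in the compact set $\P^1 \setminus \operatorname{int} \disk$, the curves of the pencil are smooth and transverse to $Z$ at $z_2$. So there is a small bidisk $\Omega \subset \sigma^{-1}(B)$ about $z_2$, not containing $z_1$, such that the member $s$ at $t$ satisfies:
\begin{enumerate}[(a)]
\item if $t \notin \operatorname{int} \disk$, then $C'_s \cap \Omega$ is a single disk, a graph over the factor of $\Omega$ transverse to $Z$;
\item if $t \in \disk$, then $s \in \cN$ and $C'_s \cap \overline \Omega \subset \Delta_s$.
\end{enumerate}
We can choose $\Omega$ so that (a) and (b) persist under small perturbations of $s_*$ and $s_\infty$ in $W$.

The hyperplane $W_x$ converges to $W_{z_2}$ as $x \to z_2$. Choose a general point $x \in \Omega \cap X^\circ$ very close to $z_2$. Then choose a general affine line $\ell = \{\tilde s_* + t\tilde s_\infty\}$ in $W_x$, with $\tilde s_*, \tilde s_\infty$ so close to $s_*, s_\infty$ that (a) and (b) hold for $\ell$.

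For $s \in \ell \cap W^\circ$ we define a sheet $\lambda(s)$ over $(s, \xi(x))$. It is the class of $\xi(m)$, where $m$ is any path from $o$ to $x$ in the subsurface
\[
\begin{cases}
\wh S_s \cup ((C'_s \cap \Omega) \setminus Z) & \text{if } t \notin \operatorname{int} \disk,\\
\wh M_s & \text{if } t \in \disk.
\end{cases}
\]
The first of these is $\wh S_s$ with a collar added along a moving branch. In both cases, Lemma \ref{lem:localpush} shows that $\lambda(s)$ does not depend on $m$. On $\partial \disk$ the first subsurface is contained in the second, so the two definitions agree. The path $m$ can locally be chosen to vary continuously with $s$. Hence $\lambda$ is a continuous section of $\mathcal Y$ over $\ell \cap W^\circ$.

Fix $s \in \ell \cap W^\circ$ with $t \in \disk$. By Fact \ref{fact:lefschetz}(2), all of $\pi_1(W_x^\circ)$ fixes the sheet $\lambda(s)$. By \eqref{eq:exact},
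\begin{equation}\label{eq:fixed}
\ker q_* \text{ fixes } \lambda(s).
\end{equation}

\para{Step 3: Loops outside the Milnor fiber} We keep this $s$, and drop it from the notation where possible. Since $H$ contains $\xi(\pi_1(\wh M))$, we can move the base vector along the $\xi$-lift of any path in $\wh M$, and the resulting subgroup is independent of the path. We continue to call it $H$. With base vector $\xi(x)$, it is the stabilizer of $\lambda(s)$ in $\pi_1(T^\times \wh E)$.

Let $\gamma$ be a loop in $T^\times(C_s \setminus \{p\})$ based at $\xi(x)$, with $\kappa(\gamma) = 1$. After a small homotopy it lies over $X^\circ$, and so defines a loop in $V$. Let $\mu \in H$ be the $\xi$-lift of a loop in $\Delta_s \setminus Z$ around one puncture. By Lemma \ref{lem:position}(2), there is a $k$ with $q_*(\gamma\mu^k) = 1$. Then $\gamma\mu^k \in H$ by \eqref{eq:fixed}, and so $\gamma \in H$.

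Now move the basepoint within $\Delta_s \setminus Z$ to a point of $\partial \Delta_s = \partial \wh M$. We have shown:
\begin{equation}\label{eq:outside}
\text{every element of $\ker \kappa$ represented by a loop in $T^\times(C_s \setminus \{p\})$ lies in $H$.}
\end{equation}

\para{Step 4: All loops} Let $\Pi \le \pi_1(T^\times \wh E)$ be the subgroup of loops lying over the closure of $\wh E \setminus \wh M$. These are loops in $T^\times(C_s \setminus \{p\})$. For $\delta \in \Pi$, put
\[
J_\delta = \{m \in \pi_1(\wh M) \mid \delta\, \xi(m)\, \delta^{-1} \in H\}.
\]
The twists $T_{a_j}$ preserve $H$ and $\xi$, and they fix $\delta$. So they preserve $J_\delta$. By \eqref{eq:outside}, $J_\delta$ contains the fundamental group of the pair of pants $Q = \Delta_s \setminus Z$. By Lemma \ref{lem:D5}(3), the curve $a_4$ meets $Q$ in one nonseparating arc. Applying Lemma \ref{lem:propagate} to $a_4, a_3, a_2, a_1$ in turn gives $J_\delta = \pi_1(\wh M)$.

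Let $N$ be the subgroup generated by the $\Pi$-conjugates of $\xi(\pi_1(\wh M))$. We have just seen that $N \le H$, and clearly $N \le \ker \kappa$. The group $\Pi$ contains the class of the fiber, so by van Kampen's theorem $\Pi$ and $\xi(\pi_1(\wh M))$ generate $\pi_1(T^\times \wh E)$. Therefore $N$ is normal and $\pi_1(T^\times \wh E) = N \cdot \Pi$. It follows that $\ker \kappa = N \cdot (\Pi \cap \ker \kappa)$, and the second factor lies in $H$ by \eqref{eq:outside}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:B}} Consider pairs $(s,z)$, where $s \in H^0(L')$ defines a smooth curve transverse to $Z$ and $z \in C'_s \cap Z$. They form a Zariski-open subset of a vector bundle over $Z$, which is connected. So all choices of $(E,b)$ in the statement are related by parallel transport, and we may take $(E,b) = (E_s, b_s)$ for any convenient $s \in W^\circ$.

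Let $B$ and $\cN$ now be attached to $s_\dagger$. Choose $s' \in W^\circ$ and consider the pencil $s_\dagger + ts'$. Let $\disk$ be a closed disk about $0$ over which it lies in $\cN$, and take $s \in W^\circ$ to be a member with $t \in \partial \disk$. The vanishing cycle $a_4$ of Lemma \ref{lem:D5} then crosses $b$ once. The other four curves of that lemma are disjoint from $b$.

\para{Step 1: Admissible curves crossing $b$} Let $a$ be admissible with $i(a,b) = 1$. Isotope $a$ to agree with $a_4$ near $b$, and let $\gamma$ be the loop given by Lemma \ref{lem:transitive} for the pair $a_4, a$. Then $\kappa(\gamma)$ is conjugate to $[a_4][a]^{-1}$, where brackets denote the images of the Johnson lifts in $\pi_1(A^\times)$. Both curves are admissible, so $\kappa(\gamma) = 1$. By Proposition \ref{prop:main}, $\Push(\gamma) \in \Gamma$. Thus $a$ lies in the $\Gamma$-orbit of $a_4$, and is a vanishing cycle.

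\para{Step 2: Generation} We claim that $\Gamma$ is generated by $\Stab_\Gamma(b)$ and $T_{a_4}$. For $t \in \P^1 \setminus \operatorname{int} \disk$, the members of the pencil are smooth and transverse to $Z$ at $z_1$. Let $w$ be a local equation for $Z$ at $z_1$. By compactness, in a fixed small bidisk about $z_1$ all of these curves are graphs over the $w$-disk. For a fixed small $\eta > 0$, the equation $|w| = \eta$ cuts out a continuous family of circles on them. At $s$, this circle is $b$.

Perturb the pencil to a general pencil in $|L|$. The circles lie in a compact subset of $X \setminus \{p\}$ and consist of smooth points of the curves, so they persist. By Fact \ref{fact:lefschetz}(2), $\Gamma$ is generated by the monodromies of loops in the new pencil. By van Kampen's theorem we need only consider loops outside $\operatorname{int} \disk$ and loops inside $\disk$.

The monodromy of a loop of the first kind fixes $b$. A loop of the second kind stays in $\cN$. Its monodromy is therefore a product $h_1h_2$, where $h_1$ is in the monodromy group of the $D_5$ singularity and $h_2$ is supported outside $B$. By Lemma \ref{lem:D5}, $h_1$ is a word in $T_{a_4}$ and four elements of $\Stab_\Gamma(b)$. Hence $h_2 \in \Gamma$, and $h_2$ fixes $b$. This proves the claim.

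Let $\Gamma'$ be generated by the twists about admissible curves crossing $b$ once. Step 1 gives $\Gamma' \le \Gamma$. This subgroup contains $T_{a_4}$, and it is normalized by $\Stab_\Gamma(b)$ by Lemma \ref{lem:constraint}. By the claim, it is normal in $\Gamma$. But the conjugates of $T_{a_4}$ generate $\Gamma$ by Fact \ref{fact:lefschetz}(1). So $\Gamma' = \Gamma$, proving (1).

\para{Step 3: The orbit of $b$} Let $b'$ be a unit curve with $i(b,b') = 1$. A neighborhood of $b \cup b'$ is $X$-trivial. By \eqref{eq:TL}, the curve $a = T_b^{\epsilon}(b')$ is admissible for a suitable sign $\epsilon$. It crosses $b$ once, so $T_a \in \Gamma$. By \eqref{eq:braid}, $b' = T_a^{\epsilon}(b)$ lies in the orbit $\Gamma b$. Translating by $\Gamma$, we conclude:
\begin{equation}\label{eq:orbit}
\text{a unit curve that crosses an element of $\Gamma b$ once belongs to $\Gamma b$.}
\end{equation}
Conversely, each generator $T_a^{\pm 1}$ from (1) takes $b$ to a unit curve crossing $b$ once. So $\Gamma b$ is exactly the set of curves $b_k$ reachable by sequences as in (2).

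By Step 1, an admissible curve crossing an element of $\Gamma b$ once is a vanishing cycle. Every vanishing cycle has this form, since it lies in the orbit of $a_4$. This proves (2). \qed

\subsection{Proof of Theorem \ref{thm:C}} The condition is necessary by Theorem \ref{thm:B}(2), because unit curves are null-homotopic in $X$. For sufficiency we use a connectivity argument in the spirit of \cite[Sections 7--8]{Sal19}. Let $h$ be given by Lemma \ref{lem:polycyclic} for $m = 2$, and set $g_0(G) = 2h+1$. For $G = 1$ take $h = 2$.

We make two observations. First, let $\Theta, \Theta'$ be disjoint $X$-trivial one-holed tori. Suppose that $\Theta$ contains some $b' \in \Gamma b$, and let $c \subset \Theta'$ be nonseparating. Join the tori by a band to form an $X$-trivial subsurface. It contains a curve $d$ crossing each of $b'$ and $c$ once. By \eqref{eq:TL}, some $T_{b'}^k(d)$ is a unit curve. It still crosses $b'$ and $c$ once, so it lies in $\Gamma b$ by \eqref{eq:orbit}. Consequently $c \in \Gamma b$ if $c$ is a unit curve, and $c$ is a vanishing cycle if $c$ is admissible.

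Second, every copy of $\Sigma_{h,1}$ in $E$ contains an $X$-trivial one-holed torus containing a unit curve. Indeed, it contains an $X$-trivial copy of $\Sigma_{2,1}$. By \eqref{eq:TL} and the Euclidean algorithm, each of the two handles contains a nonseparating curve of winding number $0$. A band sum of these two curves bounds a pair of pants with them, so it is a unit curve. It is nonseparating in $\Sigma_{2,1}$, and hence lies in a one-holed torus there.

Now let $a$ and $c$ be as in the theorem. Neighborhoods $\Theta$ of $b \cup a_4$ and $\Theta'$ of $a \cup c$ are $X$-trivial one-holed tori. By Lemma \ref{lem:connected}, there is a sequence $\Theta, \Sigma^1, \dots, \Sigma^k, \Theta'$, with each $\Sigma^j \cong \Sigma_{h,1}$ and consecutive terms disjoint. Use the second observation to choose a torus and a unit curve in each $\Sigma^j$. By the first observation and induction, all of these unit curves lie in $\Gamma b$. One more application shows that $a$ is a vanishing cycle. \qed

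\subsection{Proof of Theorem \ref{thm:A}} Suppose first that $L$ has a good point. Lemma \ref{lem:constraint} and Theorem \ref{thm:C} with $G = 1$ show that the vanishing cycles are exactly the admissible curves. So $\Gamma$ is the group generated by all admissible twists. Calderon and Salter prove in \cite{CS} that for any $r$-spin structure $\phi$ on a closed surface of genus $g \ge 5$, the twists about nonseparating curves $a$ with $\phi(a) = 0$ generate the stabilizer of $\phi$. (For $r = 1$ this is the Dehn--Lickorish theorem.) Hence $\Gamma = \Mod(E)[\phi_L]$.

Suppose next that $L$ is $3$-jet ample with no good point. As $g \ge 5$ and $X$ is simply connected, Proposition \ref{prop:good} shows that $X$ is a Hirzebruch surface and $E$ is a triple cover of $\P^1$. A curve with maps of degrees $2$ and $3$ to $\P^1$ has genus at most $2$, so $E$ is not hyperelliptic. Both assertions of the theorem are known for ample bundles on smooth toric surfaces whose general section is non-hyperelliptic of genus at least $5$, by \cite[Theorem A]{Sal19} and \cite{CS}. \qed

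\subsection{Proof of Corollary \ref{cor:K3}} We use Reider's theorem \cite{Rei} in the following form. If $D$ is a divisor on a smooth projective surface with $D^2 \ge 10$ and $D \cdot R \ge 3$ for every irreducible curve $R$, then $K + D$ is very ample. In particular $L$ is very ample, and $g = L^2/2 + 1 \ge 14$.

Steffens \cite{Ste} shows that for an ample generator $L$ of a N\'eron--Severi group of rank one, the Seshadri constant at a very general point $p$ is at least $\lfloor \sqrt{L^2} \rfloor$. So every curve $R \subset X$ has multiplicity at most $(L \cdot R)/5$ at such a point. Put $D = \sigma^*L - 4Z$. Then $D^2 = L^2 - 16 \ge 10$ and $D \cdot Z = 4$. The degree of $D$ on the strict transform of $R$ is at least $(L \cdot R)/5 \ge L^2/5 > 3$. Hence $L' = K_{X'} + D$ is very ample. Also $h^0(L') \ge (g+1) - 6 \ge 9$, so $p$ is a good point. Finally $K_X \otimes L = L$ is primitive, so $r = 1$, and Theorem \ref{thm:A} gives $\Gamma_L = \Mod(E)$. \qed

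\end{document}
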